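\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\G}{\Gamma}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\gate}{\mathfrak{g}}

\title[Hyperbolic subgroups of RACGs]{Hyperbolic subgroups of right-angled Coxeter groups via thickened crossing graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every cubulated hyperbolic group is virtually a stable subgroup of a right-angled Coxeter group (RACG). This determines the stable subgroups of RACGs up to commensurability. We then characterize the groups that are virtually quasiconvex subgroups of hyperbolic RACGs, and show that they include all $C'(1/8)$ groups, all cubulated $9$-systolic groups and all hyperbolic limit groups. We also show that a hyperbolic group acting geometrically on a $d$-dimensional CAT(0) cube complex is virtually a quasiconvex subgroup of a $d$-dimensional RACG. These results rest on a theorem about lifting short cycles from finite quotients of graphs.
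\end{abstract}

\maketitle

\section{Introduction}

Haglund--Wise \cite{HW} embedded the fundamental groups of special cube complexes, up to finite index, in right-angled Coxeter groups (RACGs). By Agol's theorem \cite{Agol}, it follows that every \emph{cubulated} hyperbolic group, meaning one that acts geometrically on a CAT(0) cube complex, is virtually a quasiconvex subgroup of a RACG. Working from the ambient group downward, Dani--Levcovitz \cite{DL} showed that the quasiconvex subgroups of a given RACG are the ones with a finite Stallings-like completion.

The Haglund--Wise embedding gives little control over the ambient group. Its defining graph is the crossing graph of a finite quotient of the cube complex, and this graph may have many cliques and squares that are absent upstairs. Douba--Fl\'echelles--Weisman--Zhu \cite{DFWZ} observe that the resulting RACG can fail to be hyperbolic even if one starts with a hyperbolic RACG. They also point out that no way of replacing it by a hyperbolic Coxeter group is known.

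Our aim is to control the ambient RACG. The first result applies to all cubulated hyperbolic groups. It concerns \emph{stable} subgroups, which Durham--Taylor \cite{DT} introduced as the analogue, in an arbitrary group, of quasiconvex subgroups of hyperbolic groups and of convex cocompact subgroups of mapping class groups.

\begin{introtheorem}[Theorem~\ref{thm_stable}]\label{A}
A group has a finite-index subgroup isomorphic to a stable subgroup of a RACG if and only if it is hyperbolic and virtually cubulated.
\end{introtheorem}

For example, every closed hyperbolic $3$-manifold group is virtually a stable subgroup of a RACG \cite{BW}, and RACGs have stable closed hyperbolic $n$-manifold subgroups for all $n\ge 2$ \cite{BHW}. By contrast, stable subgroups of one-ended right-angled Artin groups are free \cite{KMT}.

One can ask for the RACG itself to be hyperbolic. Let $\cQ$ be the class of groups having a finite-index subgroup isomorphic to a quasiconvex subgroup of a hyperbolic RACG. A \emph{square} in a graph is an induced $4$-cycle. A \emph{thickening} of the crossing graph of a cube complex is obtained by adding edges between hyperplanes at bounded distance, equivariantly under a finite-index subgroup (Definition~\ref{def_thickening}).

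\begin{introtheorem}[Theorem~\ref{thm_criterion}]\label{B}
Let $G$ be a hyperbolic group acting geometrically on a CAT(0) cube complex $X$. The following are equivalent:
\begin{enumerate}
\item $G\in\cQ$.
\item Some finite-index subgroup of $G$ acts geometrically on a CAT(0) cube complex whose vertex links have no squares.
\item The crossing graph of $X$ has a thickening with no squares.
\end{enumerate}
\end{introtheorem}

Condition (3) can be tested on any one cubulation, using geometry that need not be cubical. We verify it in two settings.

\begin{introtheorem}[Theorems~\ref{thm_systolic} and~\ref{thm_cyclic}]\label{C}
The class $\cQ$ contains every cubulated $9$-systolic group. It also contains every hyperbolic group that splits as a finite graph of groups with virtually cyclic edge groups and with vertex groups in $\cQ$.
\end{introtheorem}

Consequently, the following groups are virtually quasiconvex subgroups of hyperbolic RACGs (Corollaries~\ref{cor_sc} and~\ref{cor_limit}): finitely presented $C'(1/8)$ groups, random groups at density less than $1/16$, one-relator groups with exponent at least $5$, hyperbolic limit groups, and hyperbolic graphs of free groups with cyclic edge groups. We do not decide whether $\cQ$ contains \emph{every} cubulated hyperbolic group. In particular, this remains open for $C'(1/6)$ groups and for closed hyperbolic $3$-manifold groups.

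The dimension of the ambient group can be controlled as well.

\begin{introtheorem}[Theorem~\ref{thm_dimension}]\label{D}
A hyperbolic group acting geometrically on a $d$-dimensional CAT(0) cube complex is virtually a quasiconvex subgroup of a $d$-dimensional RACG.
\end{introtheorem}

So the $2$-dimensional RACGs studied in \cite{DL} virtually contain the fundamental group of every compact non-positively curved square complex whose fundamental group is hyperbolic.

All of these results require finite quotients of locally infinite graphs with no new short cycles. Separability can exclude any one unwanted cycle, but there are infinitely many orbits of them. We prove:

\begin{introtheorem}[Theorem~\ref{thm_lifting}]\label{E}
Let a virtually compact special hyperbolic group $G$ act on a graph $\cA$ with finitely many orbits of vertices and edges, and with quasiconvex vertex stabilizers. For every $n$ there is a finite-index normal subgroup $N\lhd G$ such that each closed walk of length at most $n$ in $N\backslash\cA$ is the image of a closed walk in $\cA$.
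\end{introtheorem}

\subsection{Relation to other works}
The idea of labeling a cube complex by its own hyperplanes is due to Haglund--Wise \cite{HW}. Graphs joining nearby hyperplanes, and their finite quotients, appear in Agol's coloring argument \cite{Agol}. The proof of Theorem~\ref{E} follows the iterated Dehn filling scheme in the appendix to \cite{Agol}, and uses Wise's malnormal special quotient theorem \cite{Wise21,AGM}. Its shortening step is modeled on work of Groves--Manning \cite{GM23}, who control products of cosets under filling in order to keep a quotient cube complex CAT(0).

Januszkiewicz--\'Swi\k{a}tkowski \cite{JS03} and Osajda \cite{Osajda} used finite quotients without short cycles to construct hyperbolic RACGs of large dimension. Otto \cite{Otto} constructed finite groups without short coset cycles.

Stable special subgroups of RACGs are characterized in \cite{Tran,Genevois,RST}, and the recognition of stable subgroups of Coxeter groups is studied in \cite{CCT}. Theorem~\ref{A} addresses the complementary question of which groups occur. Detecting the Morse property by well-separated hyperplanes, as we do in Section~\ref{sec_stable}, is an idea of Charney--Sultan \cite{CS}.

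\section{Preliminaries}

\subsection{Right-angled Coxeter groups}
For a finite simplicial graph $\G$, let $W_\G$ be the associated RACG and $\Sigma_\G$ its Davis complex. The \emph{dimension} of $W_\G$ is the largest size of a clique in $\G$. We use the following facts from \cite{Davis}. The group $W_\G$ is hyperbolic if and only if $\G$ has no squares. A word is unreduced if and only if it has two occurrences of a letter $s$ such that all letters between them are adjacent to $s$. Two reduced words for one element differ by swaps of commuting letters.

Quasiconvexity in $W_\G$ refers to the standard generators. A finitely generated subgroup $H$ is \emph{stable} if it is undistorted and, for every $\mu$, any two $(\mu,\mu)$-quasigeodesics with the same endpoints in $H$ are at Hausdorff distance bounded in terms of $\mu$. Stable subgroups are hyperbolic \cite{DT}, and they are clearly quasiconvex. A quasiconvex subgroup of $W_\G$ acts cocompactly on a convex subcomplex of $\Sigma_\G$ \cite{Haglund}.

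\subsection{Cube complexes}
Let $X$ be a CAT(0) cube complex of dimension $d$, with the combinatorial metric. For hyperplanes $h$ and $k$, we write $d(h,k)$ for the number of hyperplanes separating them. This is also the distance between their carriers $N(h)$ and $N(k)$. The \emph{crossing graph} of $X$ has the hyperplanes as vertices, with an edge for each crossing pair.

A \emph{chain} is a set of pairwise disjoint hyperplanes crossed by one geodesic. By Dilworth's theorem, any $dn$ hyperplanes crossed by a geodesic include a chain of length $n$.

Convex subcomplexes have the Helly property. Each convex subcomplex $A$ has a gate map $\gate_A$, and a hyperplane separates $\gate_A(x)$ from $\gate_A(y)$ exactly when it crosses $A$ and separates $x$ from $y$. Gate maps send convex hulls to convex hulls. The convex hull of a quasiconvex set lies in a bounded neighborhood of it \cite{Haglund}.

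Suppose a hyperbolic group $G$ acts geometrically on $X$. Then hyperplane stabilizers are quasiconvex. For some $m$, the crossing graph does not contain $K_{m,m}$ as a subgraph \cite[Section~7]{Hagen}. Moreover, $G$ is virtually compact special \cite{Agol}. A virtually compact special hyperbolic group is virtually torsion-free, and its quasiconvex subgroups are separable \cite{HW}.

\subsection{Height and Dehn filling}
Let $G$ be hyperbolic, and let $V$ be a $G$-set with finitely many orbits and quasiconvex stabilizers. The \emph{height} of $V$ is the largest size of a subset with infinite pointwise stabilizer, and is $0$ if all stabilizers are finite. The height of a quasiconvex subgroup $H$ is that of $G/H$. By \cite{GMRS}, height is finite, and for quasiconvex $Q,Q'$ there are only finitely many double cosets $QgQ'$ with $Q\cap gQ'g^{-1}$ infinite.

Let $\cP$ be a finite almost malnormal collection of infinite quasiconvex subgroups. Then $G$ is hyperbolic relative to $\cP$, and quasiconvex subgroups are relatively quasiconvex. A \emph{filling} is a quotient $G/K$, where $K$ is the normal closure of subgroups $N_P\lhd P$, for $P\in\cP$. We always take $N_P$ of finite index in $P$. A property holds for \emph{sufficiently long} fillings if it holds whenever the $N_P$ avoid a suitable finite subset of $G\setminus\{1\}$. We need four results.

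\begin{enumerate}
\item[(F1)] Sufficiently long fillings are hyperbolic \cite{Osin,GM08}. If $G$ is virtually compact special, there are finite-index subgroups $\dot P\le P$ such that $G/K$ is virtually compact special whenever $N_P\le\dot P$ for all $P$ \cite{Wise21}, \cite[Corollary~2.8]{AGM}.

\item[(F2)] Fix $D$. For sufficiently long fillings the following holds in the cusped space. If $g\in K\setminus\{1\}$ and $x$ is a vertex, then a geodesic $[x,gx]$ reaches depth $D$ in the horoball of some $aPa^{-1}$, and $d(x,\kappa gx)<d(x,gx)$ for some $\kappa\in aN_Pa^{-1}$ \cite[Lemma~2.26]{GMS}.

\item[(F3)] For quasiconvex $Q$ there is an $R$ with the following property. If a geodesic of the cusped space with endpoints in $Q$ reaches depth $R$ in the horoball of $aPa^{-1}$, then $Q\cap aPa^{-1}$ is infinite \cite[Proposition~A.6]{MMP}.

\item[(F4)] Let $H<G$ be quasiconvex of height $k\ge1$. The \emph{induced peripheral structure} consists of the commensurators of the minimal infinite intersections of conjugates of $H$, up to conjugacy. A filling of it is an \emph{$H$-filling} if $aN_Pa^{-1}\le H$ whenever $H\cap aPa^{-1}$ is infinite. In sufficiently long $H$-fillings, the image of $H$ is quasiconvex of height less than $k$ \cite[Theorem~A.16]{Agol}.
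\end{enumerate}

\section{Lifting short cycles}

In this section graphs are directed, and may have loops and multiple edges. An undirected edge counts as two directed ones. The vertices and edges of a quotient graph are the orbits of vertices and edges. A closed walk in a quotient \emph{lifts} if it is the image of a closed walk.

\begin{theorem}\label{thm_lifting}
Let $G$ be hyperbolic and virtually compact special. Suppose $G$ acts on a graph $\cA$ with finitely many orbits of vertices and edges, and with quasiconvex vertex stabilizers. For every $n$ there is a finite-index normal subgroup $N\lhd G$ such that all closed walks of length at most $n$ in $N\backslash\cA$ lift.
\end{theorem}

Let $V$ be the vertex set of $\cA$, and suppose for now that its height $k$ is positive. Let $\mathcal M$ be the set of maximal subsets $\sigma\subset V$ with infinite pointwise stabilizer, keeping only those with $|\sigma|\ge\min(k,2)$. Intersections of quasiconvex subgroups are quasiconvex, so the finiteness of double cosets shows, by induction on size, that $\mathcal M$ has finitely many orbits.

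The setwise stabilizer $P_\sigma$ of $\sigma\in\mathcal M$ is quasiconvex. By maximality,
\begin{equation}\label{eq_full}
G_v\cap P_\sigma \text{ is infinite only if } v\in\sigma .
\end{equation}
Thus the $P_\sigma$, one for each orbit, form an almost malnormal collection $\cP$. Call a filling of $(G,\cP)$ \emph{admissible} if each $N_{P_\sigma}$ fixes $\sigma$ pointwise. Since $G$ is residually finite, there are arbitrarily long admissible fillings with $N_P\le \dot P$.

\begin{lemma}\label{lem_step}
For sufficiently long admissible fillings $G/K$, all closed walks of length at most $n$ in $K\backslash\cA$ lift.
\end{lemma}

\begin{proof}
Fix orbit representatives for $V$. For $v\in V$, let $C_v$ be the set of elements of $G$ carrying a representative to $v$. It is a coset of the stabilizer of that representative, and $C_{gv}=gC_v$. Since there are finitely many orbits of edges, there is an $L$ such that $d(C_u,C_v)\le L$ for adjacent $u,v$. Let $R$ satisfy (F3) for all the representatives, and suppose triangles in the cusped space are $\delta$-slim. Take the filling long enough for (F2) with $D=2n\delta+\max(L,R)+1$.

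A closed walk of length $\ell\le n$ in $K\backslash\cA$ is the image of a walk with vertices $v_0,\dots,v_\ell=gv_0$, where $g\in K$. Fix $v_0$ and $x\in C_{v_0}$. Choose the walk and $g$ so that $d(x,gx)$ is least in the cusped space. We claim that $g=1$.

If not, let $\kappa$ and a horoball be given by (F2). Join $x$ to $gx$ by a broken geodesic whose pieces alternate between geodesics with both endpoints in $C_{v_i}$, for $0\le i\le \ell$, and geodesics of length at most $L$. Then $[x,gx]$ lies within $2n\delta$ of this path. So some piece reaches depth greater than $\max(L,R)$ in the horoball, and this piece has its endpoints in some $C_{v_i}$.

By (F3), \eqref{eq_full} and admissibility, $\kappa$ fixes $v_i$. Translate the part of the walk after $v_i$ by $\kappa$. The new walk has the same image in $K\backslash\cA$ and ends at $\kappa gv_0$. This contradicts minimality.
\end{proof}

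\begin{lemma}\label{lem_height}
For sufficiently long admissible fillings, the $G/K$-set $K\backslash V$ has quasiconvex stabilizers and height less than $k$.
\end{lemma}

\begin{proof}
If $k=1$, the infinite vertex stabilizers are the groups $P_\sigma$, and they have finite image. Suppose $k\ge2$. We reduce to a single subgroup in order to apply (F4).

Let $Q_1,\dots,Q_p$ be the stabilizers of orbit representatives of $V$. Let $F$ be free on $t_1,\dots,t_p$, and consider the quasiconvex subgroup
\[H=\langle t_1Q_1t_1^{-1},\dots,t_pQ_pt_p^{-1}\rangle< G*F .\]
View $G*F$ as a multiple HNN extension of $G$ over trivial groups. Let $o$ be the vertex of the Bass--Serre tree fixed by $G$, and let $T_H$ be the union of the $H$-translates of the edges $[o,t_io]$. This is a subtree with stabilizer $H$, and distinct translates of it share no edge.

Edge stabilizers are trivial. So if two or more translates of $T_H$ have an infinite common stabilizer, that stabilizer fixes a vertex lying in all of them. The translates through $o$ are the $gT_H$ and the $gt_i^{-1}T_H$, with $g\in G$. The group $G$ permutes the former freely, and the latter form a $G$-set isomorphic to $V$.

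It follows that $H$ has height $k$ and that its induced peripheral structure is $\cP$. By \eqref{eq_full}, admissible fillings are $H$-fillings. So by (F4), for sufficiently long ones the image $\bar H<(G/K)*F$ is quasiconvex of height less than $k$.

The same description applies to $\bar H$, with $K\backslash V$ in place of $V$. Hence $K\backslash V$ embeds equivariantly in the coset space of $\bar H$. Its stabilizers are intersections of $G/K$ with conjugates of $\bar H$, so they are quasiconvex, and its height is less than $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_lifting}]
We induct on the height $k$ of $V$. If $k=0$, then $\cA$ is locally finite and the action is proper. Up to conjugacy, only finitely many $g\neq1$ admit a walk of length at most $n$ from some $v$ to $gv$. By residual finiteness, we can choose $N$ to avoid them.

If $k>0$, choose an admissible filling $G/K$ satisfying (F1) and Lemmas~\ref{lem_step} and~\ref{lem_height}. Apply the inductive hypothesis to the action of $G/K$ on $K\backslash\cA$, and let $N$ be the preimage of the resulting subgroup. A short closed walk in $N\backslash\cA$ lifts first to $K\backslash\cA$ and then to $\cA$.
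\end{proof}

\section{From thickenings to Coxeter groups}

We now use Theorem~\ref{thm_lifting} to build a RACG whose defining graph looks locally like a prescribed graph of hyperplanes. In this section and the next, $G$ is a hyperbolic group acting geometrically on a $d$-dimensional CAT(0) cube complex $X$.

\begin{definition}[Thickening]\label{def_thickening}
A \emph{thickening} of the crossing graph is a simplicial graph $\Theta$ on the hyperplanes of $X$ that contains the crossing graph, is invariant under a finite-index subgroup of $G$, and has finitely many orbits of edges. The last condition holds exactly when there is an $r$ such that $d(h,k)\le r$ for all adjacent $h,k$. We call such an $r$ a \emph{range} for $\Theta$.
\end{definition}

\begin{proposition}\label{prop_labels}
Let $\Theta$ be a thickening of range $r$, and let $\rho\ge r$. There is a torsion-free finite-index subgroup $N\le G$ preserving $\Theta$ such that $\G=N\backslash\Theta$ is a finite simplicial graph, and the quotient map $\lambda$ has the following properties.
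\begin{enumerate}
\item If $d(h,k)\le\rho$, $d(h',k')\le\rho$, $\lambda(h)=\lambda(h')$ and $\lambda(k)=\lambda(k')$, then $(h',k')\in N\cdot(h,k)$. In particular, when $d(h,k)\le\rho$, the vertices $\lambda(h),\lambda(k)$ are equal (respectively adjacent) if and only if $h,k$ are equal (respectively adjacent).
\item Every closed walk of length $4$ in $\G$ lifts to $\Theta$.
\item Every clique of $\G$ is the image of a clique of $\Theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $G$ is torsion-free and preserves $\Theta$. Let the vertices of $\cA$ be the non-empty sets of hyperplanes with pairwise distances at most $\rho$. Join two distinct vertices if their union is also a vertex.

The convex hulls of the $\rho$-neighborhoods of the carriers in such a set have a common point, by the Helly property. Hence these sets are finite, and $\cA$ has finitely many orbits of vertices and edges. A vertex stabilizer is commensurable to an intersection of hyperplane stabilizers, so it is quasiconvex. Take $N$ from Theorem~\ref{thm_lifting} with $n=4$. We identify $h$ with the vertex $\{h\}$.

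Lifting closed walks of length $1$ shows that distinct hyperplanes within distance $\rho$ lie in distinct $N$-orbits. Lifting the closed walk formed by the images of $(h,k)$ and $(k',h')$ gives (1), and shows that $\G$ is simplicial. Property (2) is immediate.

For (3), let $s_1,\dots,s_q$ be a clique. By induction, $s_1,\dots,s_{q-1}$ lifts to a clique $\tau=\{h_1,\dots,h_{q-1}\}$ with $\lambda(h_i)=s_i$. Choose $\tau$ and $h\in\lambda^{-1}(s_q)$ so that $h$ is adjacent to $h_1,\dots,h_j$ with $j$ as large as possible. Then $j\ge1$. Suppose $j<q-1$. Put $\sigma=\{h_1,\dots,h_j\}$, and choose $h'\in\lambda^{-1}(s_{j+1})$ adjacent to $h$. The edges
\[(\tau,\sigma),\quad(\sigma,h),\quad(h,h'),\quad(h_{j+1},\tau)\]
project to a closed walk. A closed lift of it gives a new choice of $\tau$ and $h$ with a larger $j$, which is a contradiction.
\end{proof}

Label each edge of $X$ by $\lambda(h)$, where $h$ is the dual hyperplane. Every square then reads $stst$ with $s,t$ adjacent in $\G$. So after fixing a base vertex $x_0$, reading labels along paths from $x_0$ defines a map $\psi\colon X^{(0)}\to W_\G$. As the labeling is $N$-invariant, $\phi(g)=\psi(gx_0)$ is a homomorphism $N\to W_\G$, and $\psi$ is $\phi$-equivariant.

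\begin{lemma}\label{lem_isometric}
If $\rho\ge d(r+2)$, then $\psi$ is an isometric embedding. Hence $\phi$ is injective and $\phi(N)$ is undistorted.
\end{lemma}

\begin{proof}
Suppose the label of a geodesic is unreduced. Then the geodesic crosses distinct hyperplanes $h,h'$ with the same label $s$, and all hyperplanes crossed in between have labels adjacent to $s$. The latter include all hyperplanes separating $h$ from $h'$.

By Proposition~\ref{prop_labels}(1), $d(h,h')>\rho$. The first $\rho$ hyperplanes along a shortest path from $N(h)$ to $N(h')$ include a chain of length $r+2$. Its last member $k$ separates $h$ from $h'$ and satisfies $r<d(h,k)\le\rho$. So $k$ is not adjacent to $h$ in $\Theta$. By Proposition~\ref{prop_labels}(1), $\lambda(k)$ is not adjacent to $s$, a contradiction.
\end{proof}

\begin{theorem}\label{thm_dimension}
The group $G$ is virtually a quasiconvex subgroup of a $d$-dimensional RACG.
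\end{theorem}

\begin{proof}
Let $\Theta$ be the crossing graph itself, and take $\rho=2d$. The largest clique of $\Theta$ has size $d$, so $W_\G$ is $d$-dimensional by Proposition~\ref{prop_labels}(3).

If two edges at a vertex of $X$ have adjacent labels, then their hyperplanes cross, so the edges span a square. Thus a swap applied to the label of a geodesic in $X$ gives the label of another geodesic with the same endpoints. By Lemma~\ref{lem_isometric}, every geodesic of $W_\G$ between points of $\psi(X^{(0)})$ stays in $\psi(X^{(0)})$. So $\phi(N)$ is quasiconvex.
\end{proof}

\section{Stable subgroups}\label{sec_stable}

This section proves Theorem~\ref{A}. Fix $m$ such that the crossing graph of $X$ contains no $K_{m,m}$. Let $\Theta$ be the thickening in which distinct hyperplanes $h,k$ are adjacent when $d(h,k)<m$. Set $C=6md(m+2)$, and apply Proposition~\ref{prop_labels} with $\rho=C$. Lemma~\ref{lem_isometric} then applies. Let $\omega$ be the dimension of $W_\G$.

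\begin{lemma}\label{lem_clique}
If $5m\le d(h,h')\le C$, then $\lambda(h)$ and $\lambda(h')$ are distinct and non-adjacent, and their common neighbors form a clique of $\G$.
\end{lemma}

\begin{proof}
The first assertion follows from Proposition~\ref{prop_labels}(1). Let $u,u'$ be distinct common neighbors. Lift the closed walk $\lambda(h),u,\lambda(h'),u'$ to a closed walk $h_1,k,h_1',k'$ in $\Theta$. We have $d(h_1,h_1')\ge5m$, since otherwise Proposition~\ref{prop_labels}(1) would give $d(h,h')=d(h_1,h_1')<5m$.

Consider the hyperplanes separating $h_1$ from $h_1'$. One that does not cross $k$ either equals $k$ or separates $k$ from $h_1$ or $h_1'$. So fewer than $2m$ of them fail to cross $k$, and the same holds for $k'$. Hence at least $m$ of them cross both $k$ and $k'$. These cross every hyperplane separating $k$ from $k'$. It follows that $d(k,k')<m$, so $u$ and $u'$ are adjacent.
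\end{proof}

\begin{lemma}\label{lem_sequence}
Let $\gamma$ be a geodesic in $X$. There are hyperplanes $k_1,k_2,\dots$, crossed by $\gamma$ in this order, such that every subpath of length $C$ crosses one of them and $5m\le d(k_i,k_{i+1})\le C$ for all $i$.
\end{lemma}

\begin{proof}
Cut $\gamma$ into blocks of length $6md$, ignoring a shorter final piece. Each block crosses a chain $l_1,\dots,l_{6m}$, and we call $l_1$ the \emph{leader} of the block.

Let $l$ be a hyperplane crossed after this block. If $l$ does not cross $l_a$, then $l_2,\dots,l_a$ all separate $l_1$ from $l$. So if $d(l_1,l)<5m$, then $l$ crosses each of $l_{5m+1},\dots,l_{6m}$. Fewer than $m$ hyperplanes can do this. Therefore one of the next $m$ leaders, if there are that many, is at distance at least $5m$ from $l_1$. Starting with the first leader, choose the $k_i$ successively in this way.
\end{proof}

\begin{theorem}\label{thm_stable}
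A group is virtually isomorphic to a stable subgroup of a RACG if and only if it is hyperbolic and virtually cubulated.
\end{theorem}

Here ``virtually isomorphic to'' means having a finite-index subgroup isomorphic to.

\begin{proof}
A stable subgroup is hyperbolic and quasiconvex, hence cubulated. For the converse, we show that $\phi(N)$ is stable. It is undistorted, and any two of its elements are joined by the image of a geodesic of $X$. Let $\gamma\subset\Sigma_\G$ be such an image. It suffices to show that quasigeodesics with endpoints on $\gamma$ stay uniformly close to $\gamma$.

Let $H_i$ be the hyperplane of $\Sigma_\G$ dual to the edge of $\gamma$ coming from the hyperplane $k_i$ of Lemma~\ref{lem_sequence}. By Lemma~\ref{lem_clique}, $H_i$ and $H_{i+1}$ are disjoint, so the $H_i$ form a chain. The hyperplanes crossing both $N(H_i)$ and $N(H_{i+1})$ are those crossing the gate image of one carrier in the other. This image is a convex subcomplex whose edge labels lie in a clique, again by Lemma~\ref{lem_clique}. So it is a cube, and there are at most $\omega$ such hyperplanes.

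Let $y\in N(H_i)$ and $y'\in N(H_{i+1})$. Choose $p\in\gamma\cap N(H_i)$ and $p'\in\gamma\cap N(H_{i+1})$ with $d(p,p')\le C$. A hyperplane separating $y$ from $p$ separates $y$ from $y'$, or separates $p$ from $p'$, or crosses both carriers. Hence
\begin{equation}\label{eq_cost}
d(y,y')\ge d(y,\gamma)-C-\omega .
\end{equation}

Now let $\eta$ be a quasigeodesic with endpoints on $\gamma$. We may assume that $\eta$ is an edge path in which each subpath from $u$ to $v$ has length at most $\mu\, d(u,v)+\mu$, for an integer $\mu$. Put $T=C+\omega+2\mu C$. Let $\beta$ be a subpath that stays at distance at least $T$ from $\gamma$, and whose endpoints $u,v$ are at distance $T$ from points $a,b\in\gamma$. Put $\ell=d(a,b)$.

At least $\ell/C-1$ of the $H_i$ separate $a$ from $b$, and all but $2T$ of these separate $u$ from $v$. So $\beta$ has at least $\ell/C-2T-2$ edge-disjoint subpaths, each joining the carriers of two consecutive $H_i$. By \eqref{eq_cost},
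\[2\mu C\,(\ell/C-2T-2)\le|\beta|\le\mu(\ell+2T)+\mu .\]
This bounds $\ell$, and hence $|\beta|$, in terms of $\mu$, $C$ and $\omega$. Thus $\eta$ lies in a uniform neighborhood of $\gamma$. As $\gamma$ is a geodesic, the Hausdorff distance between $\gamma$ and a quasigeodesic with the same endpoints is then uniformly bounded too.
\end{proof}

\section{Hyperbolic ambient groups}

We now characterize the class $\cQ$. Call a CAT(0) cube complex \emph{square-free} if its crossing graph has no squares.

This is equivalent to its vertex links having no squares. Indeed, two edges at a vertex span a square exactly when their hyperplanes cross, so a square in a link gives a square in the crossing graph. Conversely, let $h_1,h_2,h_3,h_4$ be a square in the crossing graph. A hyperplane separating $h_1$ from $h_3$ crosses $h_2$ and $h_4$, and can replace $h_3$. So we may assume that $d(h_1,h_3)=0$, and then likewise that $d(h_2,h_4)=0$. The four carriers now share a vertex, and its link has a square.

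Say that two convex subcomplexes are \emph{close} if they are not separated by each of two disjoint hyperplanes. Close subcomplexes are at distance at most the dimension.

\begin{lemma}\label{lem_close}
Let $A_i$, for $i\in\mathbb Z/4$, be non-empty convex subcomplexes of a square-free CAT(0) cube complex. If $A_i$ is close to $A_{i+1}$ for all $i$, then $A_1$ is close to $A_3$ or $A_2$ is close to $A_4$.
\end{lemma}

\begin{proof}
Otherwise there are halfspaces $U_i\supset A_i$, bounded by hyperplanes $h_i$, such that $U_i\cap U_{i+2}=\emptyset$ and $h_i\ne h_{i+2}$.

Suppose $U_1\cap U_2=\emptyset$. As $A_1$ and $A_2$ are close, $h_1=h_2$. Then $U_3\subsetneq U_2$ and $U_4\subsetneq U_1$, so the disjoint hyperplanes $h_3,h_4$ separate $A_3$ from $A_4$. This is impossible. By symmetry, $U_i$ meets $U_{i+1}$ for all $i$.

So each of $U_1,U_3$ meets each of $U_2,U_4$. Hence $h_1$ and $h_3$ both cross $h_2$ and $h_4$, and the $h_i$ form a square.
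\end{proof}

The next lemma transfers hyperplanes to another space on which the group acts.

\begin{lemma}\label{lem_transfer}
Let $G$ act geometrically on a CAT(0) cube complex $X$, and properly and cocompactly on a locally finite graph $Y$, not necessarily connected.
\begin{enumerate}
\item There is an equivariant family of non-empty sets $A_0(h)\subset Y^{(0)}$, indexed by the hyperplanes of $X$ and finite modulo $\Stab(h)$, such that $A_0(h)$ meets $A_0(k)$ whenever $h$ crosses $k$.
\item Let $B(h)\subset Y^{(0)}$ be any equivariant family with $B(h)$ finite modulo $\Stab(h)$. For each $n$, there are finitely many orbits of pairs $(h,k)$ with $d(B(h),B(k))\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix vertices $x_0\in X$ and $y_0\in Y$, and suppose that $Gx_0$ is $L$-dense in $X$. For (1), take $A_0(h)=\{gy_0 : d(gx_0,N(h))\le L\}$. For (2), the pairs $(h,y)$ with $y\in B(h)$ fall into finitely many orbits. Since vertex stabilizers are finite, each $y$ lies in only finitely many $B(h)$, and the claim follows.
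\end{proof}

\begin{theorem}\label{thm_criterion}
Let a hyperbolic group $G$ act geometrically on a CAT(0) cube complex $X$. The following are equivalent:
\begin{enumerate}
\item $G\in\cQ$.
\item Some finite-index subgroup of $G$ acts geometrically on a square-free CAT(0) cube complex.
\item The crossing graph of $X$ has a thickening with no squares.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). A quasiconvex subgroup of a hyperbolic RACG acts geometrically on a convex subcomplex of the Davis complex. The links of this subcomplex are induced subgraphs of the defining graph, so they have no squares. This gives (2).

Assume (2), and let $Y$ be the square-free complex. Apply Lemma~\ref{lem_transfer} to the finite-index subgroup, and let $A(h)$ be the convex hull of $A_0(h)$ in $Y$. It is cocompact under the stabilizer of $h$, because that stabilizer is quasiconvex. Join distinct $h,k$ when $A(h)$ and $A(k)$ are close. The resulting graph is a thickening by Lemma~\ref{lem_transfer}, and has no squares by Lemma~\ref{lem_close}.

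Assume (3), and apply Proposition~\ref{prop_labels} with $\rho=d(r+2)$. A square of $\G$ would lift to a closed walk in $\Theta$, and this walk would itself be a square. So $W_\G$ is hyperbolic. By Lemma~\ref{lem_isometric}, $N$ embeds in $W_\G$ as an undistorted, hence quasiconvex, subgroup.
\end{proof}

\section{Systolic and small cancellation groups}

This section proves the first half of Theorem~\ref{C}. A \emph{$9$-systolic complex} is a simply connected flag simplicial complex whose vertex links have no induced cycle of length between $4$ and $8$. A group is \emph{$9$-systolic} if it acts geometrically on one. A full subcomplex is \emph{convex} if its $1$-skeleton is geodesically convex.

We use three facts about a locally finite $9$-systolic complex $Y$. First, $Y$ is hyperbolic \cite{JS06}. Second, an embedded cycle in $Y$ is filled by a simplicial map from a triangulated disk, and in a filling with fewest triangles each interior vertex lies in at least $9$ triangles \cite[Section~1]{JS06}. Third, the convex hull of a quasiconvex set lies in a bounded neighborhood of it \cite{HS}.

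\begin{lemma}\label{lem_systolic}
Let $A_i$, for $i\in\mathbb Z/4$, be convex subcomplexes of $Y$ with $d(A_i,A_{i+1})\le1$ for all $i$. Then $d(A_1,A_3)\le1$ or $d(A_2,A_4)\le1$.
\end{lemma}

\begin{proof}
Suppose not. Consider closed paths $\gamma=\alpha_1e_1\alpha_2e_2\alpha_3e_3\alpha_4e_4$, where $\alpha_i$ is a possibly trivial path in $A_i$ and $e_i$ has length at most $1$. Each has length at least $4$.

A shortest such path is an induced cycle. Indeed, suppose that two of its vertices are equal or adjacent in $Y$, but are at distance at least $2$ along $\gamma$. They cannot lie on $\alpha_i$ and $\alpha_{i+2}$. So they lie on a single $\alpha_i$, or on $\alpha_i$ and $\alpha_{i+1}$, and in both cases $\gamma$ can be shortened.

Among the shortest paths, choose $\gamma$ with a filling disk $\Delta$ having fewest triangles. Let $t(v)$ be the number of triangles at a vertex $v$ of $\Delta$. Since $\gamma$ is induced, $\Delta$ has an interior vertex, and $t(v)\ge2$ for every $v\in\partial\Delta$.

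Suppose that $v$ is an interior vertex of some $\alpha_i$ and that $t(v)=2$. The neighbors of $v$ on $\gamma$ are at distance $2$ in $Y$. By convexity, the third neighbor of $v$ in $\Delta$ maps into $A_i$. Rerouting $\alpha_i$ through it gives another shortest path, with a smaller filling. So $t(v)\ge3$ for every boundary vertex other than the endpoints of the $\alpha_i$, of which there are at most $8$. The Gauss--Bonnet formula now gives the contradiction
\[6=\sum_{v\in\partial\Delta}(3-t(v))+\sum_{v\notin\partial\Delta}(6-t(v))\le 8-3 .\qedhere\]
\end{proof}

\begin{theorem}\label{thm_systolic}
Every cubulated $9$-systolic group lies in $\cQ$.
\end{theorem}

\begin{proof}
Let the group act geometrically on a CAT(0) cube complex $X$ and on a $9$-systolic complex $Y$. Let $A(h)\subset Y$ be the convex hull of the set $A_0(h)$ from Lemma~\ref{lem_transfer}. It is $\Stab(h)$-cocompact. Join distinct hyperplanes $h,k$ when $d(A(h),A(k))\le1$. This is a thickening, and it has no squares by Lemma~\ref{lem_systolic}. Now apply Theorem~\ref{thm_criterion}.
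\end{proof}

\begin{corollary}\label{cor_sc}
The class $\cQ$ contains all finitely presented $C'(1/8)$ groups, and all one-relator groups $\langle S\mid w^n\rangle$ with $S$ finite and $n\ge5$. With overwhelming probability, it contains a random group at density less than $1/16$.
\end{corollary}

\begin{proof}
A group with a finite $C(9)$ presentation is $9$-systolic, through its action on Wise's nerve of the cover of the Cayley complex by cells \cite[Section~7]{OP}. A $C'(1/8)$ presentation is $C(9)$, and the group it defines is cubulated \cite{Wise04}. The presentation $\langle S\mid w^n\rangle$ is $C(2n)$ \cite{Pride}, and defines a cubulated group \cite{Wise21}. Random groups at density less than $1/16$ are $C'(1/8)$ \cite{Ollivier}.
\end{proof}

\section{Splittings over virtually cyclic subgroups}

We finish by proving the second half of Theorem~\ref{C}. Lemma~\ref{lem_close} rules out squares inside each vertex group. To rule out squares that straddle an edge group, we round the traces of hyperplanes on that edge group to a coarse grid.

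\begin{theorem}\label{thm_cyclic}
Let $G$ be a hyperbolic group that splits as a finite graph of groups with virtually cyclic edge groups. If the vertex groups lie in $\cQ$, then so does $G$.
\end{theorem}

\begin{proof}
The edge groups are quasiconvex, and hence so are the vertex groups. By Wise's quasiconvex hierarchy theorem \cite{Wise21}, $G$ is virtually compact special. Using separability and Theorem~\ref{thm_criterion}, we pass to a finite-index subgroup and assume the following. The group $G$ is torsion-free and acts geometrically on a CAT(0) cube complex $X$. Each vertex stabilizer $G_v$ of the Bass--Serre tree acts geometrically on a square-free CAT(0) cube complex $Y_v$. We choose the $Y_v$ equivariantly, so that $G$ acts freely and cocompactly on $Y=\bigsqcup Y_v$.

\medskip\noindent\textit{The tree.}
Partition the edges of the Bass--Serre tree into \emph{cylinders}. Two edges are in the same cylinder if their stabilizers are non-trivial and lie in the same maximal cyclic subgroup. An edge with trivial stabilizer is a cylinder by itself. Maximal cyclic subgroups are malnormal, so cylinders are finite subtrees.

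Replace each cylinder by the cone on its vertex set, obtaining a bipartite tree $T$. We write $v$ for its \emph{ordinary} vertices and $c$ for its \emph{cone} vertices. Each $G_c$ is cyclic or trivial, and $G_c\cap G_{c'}=1$ for $c\ne c'$. If $v$ is adjacent to $c$, then $G_{vc}=G_v\cap G_c$ has finite index in $G_c$.

Let $L_c$ be a copy of $\mathbb R$ on which a generator of $G_c$ translates by $1$, or a point if $G_c$ is trivial. For each edge $vc$, choose a non-empty $G_{vc}$-cocompact convex subcomplex $Z_{vc}\subset Y_v$ and a map $t_{vc}\colon Z_{vc}^{(0)}\to L_c$. Make all these choices $G$-equivariantly. The maps
\[\tau_{vc}=t_{vc}\circ\gate_{Z_{vc}}\colon Y_v^{(0)}\to L_c\]
are uniformly Lipschitz.

\medskip\noindent\textit{Traces of hyperplanes.}
Let $h$ be a hyperplane of $X$ and let $Q=\Stab(h)$. Choose a $Q$-cocompact subtree of $T$ containing every $v$ for which $Y_v$ meets the set $A_0(h)$ of Lemma~\ref{lem_transfer}. Add the cone vertices $c$ adjacent to this subtree with $Q\cap G_c\ne1$. They form finitely many $Q$-orbits, because each $Q\cap G_v$ is quasiconvex. Finally, add all neighbors of the cone vertices now present. Call the resulting $Q$-cocompact subtree $S(h)$. It has two properties:
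\begin{enumerate}
\item[(a)] If $c\in S(h)$, then every neighbor of $c$ is in $S(h)$.
\item[(b)] If $c\notin S(h)$ is adjacent to $S(h)$, then $Q\cap G_c=1$.
\end{enumerate}
For (b), note that if $v$ was added last, as a neighbor of $c'$, then $Q\cap G_v\le G_{c'}$.

For each $v\in S(h)$, choose a non-empty convex $(Q\cap G_v)$-cocompact subcomplex $A_v(h)\subset Y_v$ containing $A_0(h)\cap Y_v$. We choose the $S(h)$ and $A_v(h)$ equivariantly. There is a constant $D$ such that the following hold for all $h$, all $v\in S(h)$ and all $c$ adjacent to $v$.
\begin{enumerate}
\item[(c)] If $c\notin S(h)$, then $\tau_{vc}(A_v(h))$ has diameter at most $D$.
\item[(d)] If $c'\ne c$ is a neighbor of $v$ in $S(h)$, then $\tau_{vc}(Z_{vc'})$ lies in the $D$-neighborhood of $\tau_{vc}(A_v(h))$.
\item[(e)] If $\tau_{vc}$ maps a set into an interval, then it maps the convex hull of the set into the $D$-neighborhood of that interval.
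\item[(f)] The image of $t_{vc}$ is $D$-dense, and close subcomplexes of $Y_v$ have $\tau_{vc}$-images within distance $D$ of each other.
\end{enumerate}
Here (c) follows from (b), since in a hyperbolic group a long projection between translates of fixed quasiconvex subgroups forces an infinite intersection of the stabilizers. For the same reason, $\tau_{vc}(Z_{vc'})$ is uniformly bounded. By cocompactness $Z_{vc'}$ is also uniformly near $A_v(h)$, which gives (d). Property (e) holds because gates preserve hulls and the $t_{vc}$-preimages of intervals are uniformly quasiconvex. Property (f) is clear.

\medskip\noindent\textit{Rounding.}
Fix an integer $M>11D$. By separability, there is a finite-index normal subgroup $G_1\lhd G$ such that each $G_1\cap G_c$ translates $L_c$ by multiples of $M$. Mark a translate of $M\mathbb Z$ in each line $L_c$, equivariantly under $G_1$.

For $c\in S(h)$, let $I_c(h)$ be the smallest interval with marked endpoints containing $\tau_{vc}(A_v(h))$ for all neighbors $v$ of $c$. If $Q\cap G_c\ne1$, or if $L_c$ is a point, put $I_c(h)=L_c$ instead. Two such intervals in $L_c$ either meet or are at distance at least $M$.

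For $v\in S(h)$, let $B_v(h)$ be the convex hull of $A_v(h)$ together with all $z\in Z_{vc}^{(0)}$ such that $c\in S(h)$ and $d(t_{vc}(z),I_c(h))\le D$. The union of the $B_v(h)$ is $(Q\cap G_1)$-cocompact. By (c), (d) and (e), for $c$ adjacent to $v$,
\begin{equation}\label{eq_traces}
\begin{aligned}
&\tau_{vc}(B_v(h))\text{ lies within }2D\text{ of }I_c(h) &&\text{if }c\in S(h),\\
&\tau_{vc}(B_v(h))\text{ has diameter at most }5D &&\text{if }c\notin S(h).
\end{aligned}
\end{equation}

Let $\Theta$ join distinct hyperplanes $h,k$ if $B_v(h)$ and $B_v(k)$ are close for some $v\in S(h)\cap S(k)$. By Lemma~\ref{lem_transfer}, $\Theta$ is a thickening.

Suppose that $c\in S(h)\cap S(k)$ and that $v$ is adjacent to $c$. If $I_c(h)$ meets $I_c(k)$, then $B_v(h)$ meets $B_v(k)$ by (f). If not, these subcomplexes are not close, by \eqref{eq_traces} and (f). The answer does not depend on $v$, and $S(h)\cap S(k)$ is connected. Therefore, if $h$ and $k$ are adjacent, then $B_v(h)$ and $B_v(k)$ are close for \emph{every} $v\in S(h)\cap S(k)$.

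\medskip\noindent\textit{There are no squares.}
Let $h_1,h_2,h_3,h_4$ be a $4$-cycle in $\Theta$. If the trees $S(h_i)$ meet pairwise, then they share a vertex, which we may take to be ordinary by (a). Lemma~\ref{lem_close} then gives a diagonal.

Otherwise we may assume that $S(h_1)\cap S(h_3)=\emptyset$. The shortest path from $S(h_1)$ to $S(h_3)$ lies in both $S(h_2)$ and $S(h_4)$. By (a), its first edge is $vc$ with $v\in S(h_1)$ and $c\notin S(h_1)$. Both $B_v(h_2)$ and $B_v(h_4)$ are close to $B_v(h_1)$. By \eqref{eq_traces} and (f),
\[d\big(I_c(h_2),I_c(h_4)\big)\le 2D+D+5D+D+2D<M .\]
So these intervals meet, and $h_2$ is adjacent to $h_4$. Thus $\Theta$ has no squares, and $G\in\cQ$ by Theorem~\ref{thm_criterion}.
\end{proof}

\begin{corollary}\label{cor_limit}
The class $\cQ$ contains all hyperbolic limit groups, and all hyperbolic groups that split as finite graphs of finitely generated virtually free groups with virtually cyclic edge groups.
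\end{corollary}

\begin{proof}
Finitely generated virtually free groups act geometrically on trees, so they lie in $\cQ$. This gives the second claim. A limit group has a finite hierarchy of splittings over trivial and cyclic subgroups, ending in free, free abelian and surface groups \cite{Sela}. In a hyperbolic limit group, every group in this hierarchy is quasiconvex and hence hyperbolic. The terminal groups are then free groups or hyperbolic surface groups, which lie in $\cQ$ by the second claim. Now apply Theorem~\ref{thm_cyclic} inductively.
\end{proof}

\end{document}
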